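\documentclass[11pt]{amsart}
\usepackage[OT2,T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\DeclareSymbolFont{cyr}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyr}{"58}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem*{cor*}{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbf Z}\newcommand{\Q}{\mathbf Q}
\newcommand{\A}{\mathbf A}\renewcommand{\P}{\mathbf P}
\newcommand{\CH}{\mathrm{CH}}\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Pic}{\mathrm{Pic}}\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sel}{\mathrm{Sel}}\newcommand{\dv}{\operatorname{div}}
\newcommand{\sC}{\mathsf C}\newcommand{\sD}{\mathsf D}
\newcommand{\sE}{\mathsf E}\newcommand{\sM}{\mathsf M}
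\newcommand{\sK}{\mathsf K}\newcommand{\cZ}{\mathcal Z}
\newcommand{\cG}{\mathcal G}\newcommand{\fS}{\mathfrak S}

\title{Zero-cycles on homogeneous spaces and Poitou--Tate duality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Harpaz and Wittenberg determined the image of the map
$\CH_0(X)\to\prod_v\CH_0(X_{k_v})$ for a smooth compactification $X$ of a
homogeneous space of a connected linear group over a number field $k$. We
determine its kernel. It is dual to a finite Selmer group attached to the Galois
module $H^2(\bar X,\Q/\Z(1))$. This extends their exact sequence by two terms on
the left. The stabilizer is arbitrary, and $X$ need not have a zero-cycle of
degree~$1$.
\end{abstract}
\maketitle

\section{Introduction}

The local-global study of zero-cycles began with two questions: which families
of local classes come from a global class, and how far is that class from being
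unique? For a smooth projective variety $X$ over a number field $k$, both concern
the complex
\begin{equation}\label{eq:E}
\CH_0(X)\longrightarrow\CH_{0,\A}(X)\longrightarrow\Br(X)^D .
\end{equation}
Here $(-)^D=\mathrm{Hom}(-,\Q/\Z)$, and $\CH_{0,\A}(X)$ is the product of the
groups $\CH_0(X_{k_v})$, taken modulo norms from $\mathbf C$ at the infinite
places. Let $\Sha_0(X)$ be the kernel of the first arrow. Colliot-Th\'el\`ene and
Sansuc \cite{CTS81} proposed an answer to both questions for rational surfaces.

\begin{conj}\label{conj}
If $X$ is a geometrically rational surface, then \eqref{eq:E} is exact and
$\Sha_0(X)\simeq\Sha^1(k,T)$, where $T$ is the torus with character group
$\Pic(\bar X)$.
\end{conj}

Colliot-Th\'el\`ene \cite{CT83} embedded $\Sha_0(X)$ in $\Sha^1(k,T)$, and
Salberger \cite{Sal} proved the conjecture for conic bundles over $\P^1$. The
exactness of \eqref{eq:E}, known as conjecture $(E)$, is now expected for all
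rationally connected varieties. Harpaz and Wittenberg
\cite[Th\'eor\`eme~A]{HW20} proved it for smooth compactifications of homogeneous
spaces of linear groups. Since then, Linh and Wang \cite{LW} have shown that the
algebraic Brauer group controls the degrees of zero-cycles on these spaces, and
Demeio \cite{De} has extended the companion theorem on rational points to finite
solvable stabilizers. These later results concern the first question. The
classical results on the second rest on methods for cycles of codimension~$2$ or
for fibrations over curves.

We answer the second question for all homogeneous spaces. Their geometric Brauer
group may be non-zero, so the torus $T$ has to be replaced with the Galois module
\[
H(X)=H^2(\bar X,\Q/\Z(1)),
\]
an extension of $\Br(\bar X)$ by $\Pic(\bar X)\otimes\Q/\Z$. Suppose that $X$ is
rationally connected, of dimension $d$. The Galois action on $H(X)$ factors
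through a finite group $\mathfrak g=\mathrm{Gal}(L/k)$. Let
$\Sha^1_\omega(k,H(X))$ be the group of classes in $H^1(k,H(X))$ that vanish at
almost all places. By Chebotarev's theorem, it is the finite group of classes in
$H^1(\mathfrak g,H(X))$ that vanish on all cyclic subgroups. The higher Chow group
$\CH^d(X_{k_v},1)$ pairs with $H^1(k_v,H(X))$ (see \S\ref{ss:theta}), and we put
\[
\Sel(X)=\{\,b\in\Sha^1_\omega(k,H(X)) : b_v\text{ is orthogonal to }
\CH^d(X_{k_v},1)\text{ for all }v\,\}.
\]

\begin{thmintro}\label{A}
Let $X$ be a smooth projective compactification of a homogeneous space of a
connected linear algebraic group over a number field $k$. There is a canonical
exact sequence
\[
\prod_v\CH^d(X_{k_v},1)\to\Sha^1_\omega(k,H(X))^D\to\CH_0(X)\to\CH_{0,\A}(X)
\to\Br(X)^D .
\]
In particular, there is a perfect pairing of finite groups
$\Sha_0(X)\times\Sel(X)\to\Q/\Z$.
\end{thmintro}

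Exactness at $\CH_{0,\A}(X)$ is the theorem of Harpaz and Wittenberg, which our
proof uses. The higher Chow groups play a role only at the finitely many places
whose decomposition group in $\mathfrak g$ is not cyclic.

\begin{cor*}
Let $X$ be as in Theorem~\ref{A}.
\begin{enumerate}
\item The group $\Sha_0(X)$ surjects onto $\Sha^1(k,H(X))^D$. This map is an
isomorphism if all decomposition groups in $\mathfrak g$ are cyclic. Its target is
$\Sha^1(k,T)$ if $\Br(\bar X)=0$.
\item If the Sylow subgroups of $\mathfrak g$ are cyclic, then $\Sha_0(X)=0$.
\item If $X$ compactifies a torus, then $\Sha_0(X)\simeq\Sha^1(k,T)$. Thus the
whole of Conjecture~\ref{conj} holds for $X$, in any dimension.
\end{enumerate}
\end{cor*}

One half of the duality does not require a group action. Write $A_0$ for the
degree~$0$ part of $\CH_0$.

\begin{thmintro}\label{B}
Let $X$ be a smooth projective rationally connected variety over a number field
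$k$. Assume that $A_0(X_F)=0$ for every countable field $F\supset k$ of
cohomological dimension $\leq1$. Then $\Sha_0(X)$ embeds canonically in
$\Sel(X)^D$.
\end{thmintro}

Homogeneous spaces satisfy this hypothesis (Proposition~\ref{p:cd1}). We use it
in the following way: \emph{the generic zero-cycle becomes constant after
finitely many Brauer classes have been split, so a zero-cycle of degree $0$ is
trivial once it lifts through the corresponding tower of Severi--Brauer
fibrations.} We lift cycles together with their local rational equivalences. The
remaining obstruction is controlled by Kato's conjectures, proved by Jannsen
\cite{Ja} and Kerz--Saito \cite{KeS}. At the good places we rely on the recent
preprint of Tian and Xu \cite{TX} on one-cycles. For the other half of the
duality, we apply the theorem of Harpaz and Wittenberg to the twists of a
universal gerbe, much as descent theory uses the twists of a universal torsor.

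The pairing is constructed in \S\ref{s:sec}. The lifting of rational equivalences
is the subject of \S\ref{s:lift}, and the comparison with \'etale cohomology that
of \S\ref{s:et}. In \S\ref{s:cd1} we treat fields of cohomological
dimension~$1$. In \S\ref{s:sym} we pass to symmetric powers in order to acquire a
rational point. The theorems are proved in \S\ref{s:end}.

\medskip
\emph{Notation and terminology.}
Fields have characteristic $0$ and varieties are quasi-projective. Rationally
connected varieties are smooth and projective. We fix a number field $k$, with
algebraic closure $\bar k$ and set of places $\Omega$. Finite sets of places
always contain the infinite ones. The Cartier dual of a finite Galois module $M$
is $M^\vee$. If $Y$ is rationally connected, some integer $N_Y\geq1$ kills
$A_0(Y_F)$ for all $F\supset k$ \cite[Proposition~11]{CT05}. These groups vanish
for algebraically closed $F$, so $\Sha_0(Y)$ is also the kernel of
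$\CH_0(Y)\to\prod_v\CH_0(Y_{k_v})$.

\emph{From now on $k_v\subset\bar k$ denotes the algebraic closure of $k$ in its
completion at $v$}, and $Y_v=Y_{k_v}$. The completion is a filtered union of smooth
$k_v$-algebras, whose points over the completion can be approximated by
$k_v$-points. By specialization and by (R) below, this convention changes neither
$\Sha_0$ nor Suslin homology with finite coefficients, nor $\Sel$.

We freely move zero-cycles into dense open subsets. We also use the moving lemma
for higher Chow groups \cite[Part~I, Theorem~II.3.5.14]{Le}, in this form.

\smallskip\noindent(M) Let $U$ be a dense open subset of a smooth projective
variety $B$. A zero-cycle on $U$ that vanishes in $\CH_0(B)$ equals
$\varphi_*\dv f$, where $\varphi:\Gamma\to B$ is a morphism from a smooth
projective curve, possibly disconnected, $\varphi^{-1}(U)$ is dense, and $f$ is a
unit outside $\varphi^{-1}(U)$.

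\section{A secondary class for zero-cycles}\label{s:sec}

\subsection{Preliminaries on Suslin homology}
For a smooth variety $U$, let $\sC_*(U)$ be the Suslin complex of finite
correspondences $\Delta^*\to U$, and let $h_*(U)$ be its homology. A \emph{chain}
is an element $\gamma\in\sC_1(U)$, with boundary
$\partial\gamma=\gamma(1)-\gamma(0)$. If $U$ is projective of dimension $d$, then
$h_i(U)=\CH^d(U,i)$. We use three results of Suslin and Voevodsky \cite{SV}.

\smallskip\noindent(SV1) Over $\bar k$, the group $h_i(U,\Z/n)$ is dual to
$H^i(U,\Z/n)$.

\smallskip\noindent(SV2) Let $T^h$ be the henselization of a smooth variety $T$
at a rational point $o$. Let $C^\circ$ be an affine curve over $T^h$, the
complement of a finite subscheme $C_\infty$ in a smooth projective curve $C$. The
Suslin complex of $C^\circ/T^h$ has homology $\Pic(C,C_\infty)$, concentrated in
degree $0$. By proper base change, specialization at $o$ is injective on this
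group modulo $n$ and bijective on its $n$-torsion.

\smallskip\noindent(SV3) A homotopy invariant presheaf with transfers that is
killed by $n$ takes the same value on $T^h$ and on $o$.

\smallskip
Over $k_v$, an \'etale neighbourhood of $o$ provides a $v$-adic neighbourhood of
$o$. Hence (SV3) gives:

\smallskip\noindent(R) For an algebraic family of cycles of the complex
$\sC_*(U_v)/n$, or of a cone of such complexes, parametrized by a smooth
$k_v$-variety $T$, the homology class is locally constant on $T(k_v)$.

\smallskip
Let $c:T\to U_v$ be a finite correspondence. By (SV3) there is a family of chains
$\varepsilon$ over $T^h$ with $\partial\varepsilon\equiv c-c(o)$ and
$\varepsilon(o)\equiv0$ modulo $n$. It is unique up to homology modulo $n$. For
$t\in T(k_v)$ near $o$, we call $\varepsilon(t)$ the \emph{small chain} from
$c(o)$ to $c(t)$. By uniqueness, its germ at $o$ is functorial in $(T,o)$ and
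in $U$.

\begin{rmk}\label{r:exact}
Let $z$ be a zero-cycle of degree $0$ on a rationally connected variety $Y$. A
chain $\gamma$ with $\partial\gamma\equiv z$ modulo $nN_Y$ is congruent modulo $n$
to a chain with boundary $z$. Indeed $z=\partial\gamma+nN_Yw$ with $\deg w=0$, and
$N_Yw$ is a boundary.
\end{rmk}

\begin{lem}\label{l:wa}
Let $U$ be a dense open subset of a smooth projective variety $B$ over $k$. Let
$S\subset\Omega$ be finite and $n\geq1$. Suppose that $z\in Z_0(U)$ is rationally
equivalent on $B_v$ to $y_v\in Z_0(U_v)$ for $v\in S$. Then $z$ is rationally
equivalent on $B$ to a cycle on $U$ that equals $y_v$ in $h_0(U_v)/n$ for
$v\in S$.
\end{lem}

\begin{proof}
Apply (M) to each $z-y_v$. The curves obtained descend to number fields. Regard
them as curves over $k$ and let $\Gamma$ be their disjoint union. Then
$z-y_v=\varphi_*\dv f_v$, where $f_v$ is a function on $\Gamma_v$ that is a unit
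along $\Gamma_\infty=\varphi^{-1}(B\setminus U)$. Choose $f$ on $\Gamma$ such that
each $f/f_v$ restricts to an invertible $n$th power on $\Gamma_{\infty,v}$. Then
$\dv(f/f_v)$ is divisible by $n$ in $\Pic(\Gamma_v,\Gamma_{\infty,v})$, so
$z-\varphi_*\dv f$ has the required property.
\end{proof}

\subsection{Poitou--Tate duality}
For $S\subset\Omega$, let $H^j_S(k,-)$ be the cohomology of the homotopy fibre of
$R\Gamma(k,-)\to\prod_{v\in S}R\Gamma(k_v,-)$. Let $M$ be a finite Galois module.
A class in $H^2_\Omega(k,M)$ is given by a $2$-cocycle $m$ and local cochains
$t_v$ with $dt_v=m$. For $b\in\Sha^1_\omega(k,M^\vee)$, write $b\cup m=d\eta$,
using $H^3(k,\mathbf G_m)=0$. The finite sum
$\sum_v\mathrm{inv}_v(b\cup t_v+\eta)$ defines a homomorphism
\begin{equation}\label{eq:pt}
H^2_\Omega(k,M)\longrightarrow\Sha^1_\omega(k,M^\vee)^D ,
\end{equation}
functorial in $M$. The sum does not depend on $t_v$ when $b_v=0$.

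\smallskip\noindent(PT1) If $S$ is finite, then $H^j_S(k,M)=0$ for $j\geq3$.

\smallskip\noindent(PT2) The map \eqref{eq:pt} is onto, and its kernel dies in
$H^2_S(k,M)$ for every finite $S$.

\smallskip
Both follow from the Poitou--Tate theorems \cite[VIII.6, IX.2]{NSW}. For (PT1),
the map $H^j(k,M)\to\prod_{v\in S}H^j(k_v,M)$ is onto for $j=2$ and bijective for
$j\geq3$. For (PT2), the map \eqref{eq:pt} induces the duality between
$\Sha^2(k,M)$ and $\Sha^1(k,M^\vee)$. It also induces the duality between
$\Sha^1_\omega(k,M^\vee)/\Sha^1(k,M^\vee)$ and the quotient of
$\prod_vH^1(k_v,M)$ by the closure of $H^1(k,M)$.

\subsection{The secondary class}\label{ss:theta}
Let $X$ be rationally connected. As $\bar X$ is simply connected, the module
$M_n=h_2(\bar X,\Z/n)$ has Cartier dual $H(X)[n]$. Let $I^\bullet$ be an injective
resolution of $M_n$ in the category of \'etale sheaves with transfers killed by
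$n$, or by any fixed multiple of $n$. Its sections compute \'etale cohomology
\cite[Lecture~6]{MVW}. The Hochschild--Serre spectral sequence identifies
$H^2(I^\bullet(X)/I^\bullet(k))$ with the group of Galois endomorphisms of $M_n$.
Let $u\in I^2(X)$ represent the identity.

If $z$ is a zero-cycle of degree $0$, then $u(z)\in I^2(k)$ is a cocycle. If
$\gamma$ is a chain on $X_v$, homotopy invariance lets us write $\gamma^*u=ds$
modulo constants, with $s\in I^1(\A^1_{k_v})$. Put $\int_\gamma u=s(1)-s(0)$. This
is well defined up to a coboundary, and $d\int_\gamma u=u(\partial\gamma)$. In
particular we get a map $h_1(X_v)\to H^1(k_v,M_n)$. Together with local duality,
it gives the pairing used in the introduction.

Let $\cZ(X)$ be the group of pairs $(z,(\gamma_v)_{v\in\Omega})$, where
$z\in Z_0(X)$ and $\gamma_v$ is a chain on $X_v$ with $\partial\gamma_v=z$. Such a
pair has a class $(u(z),(\int_{\gamma_v}u)_v)\in H^2_\Omega(k,M_n)$, independent of
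all choices. The description by cyclic subgroups shows that
$\Sha^1_\omega(k,H(X))=\varinjlim_n\Sha^1_\omega(k,M_n^\vee)$. Hence
\eqref{eq:pt} yields a homomorphism
\[
\theta:\cZ(X)\longrightarrow\Sha^1_\omega(k,H(X))^D .
\]
It commutes with finite correspondences, and it kills
$(\partial\gamma,(\gamma)_v)$ for every chain $\gamma$ over $k$. Since the target
is finite, there are $n_0$ and a finite set $S_0$ such that $\theta$ depends only
on $z$ and on the $\gamma_v$ for $v\in S_0$, up to homology modulo $n_0$.

We shall prove the following statement.

\begin{thm}\label{t:main}
\textup{(i)} If $X$ is as in Theorem~\ref{B} and $\theta(z,(\gamma_v))=0$, then
$z=0$ in $\CH_0(X)$.

\textup{(ii)} If $X$ is as in Theorem~\ref{A}, then $\theta$ is surjective.
\end{thm}

\section{Lifting chains along Severi--Brauer fibrations}\label{s:lift}

\subsection{Statement}\label{ss:setup}
Let $U$ be a smooth, affine, geometrically connected variety over $k$, of
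dimension $d\geq1$. Let $U'\to U$ be a finite \'etale cover. Let $\pi:P\to U$ be
the Weil restriction of a Severi--Brauer scheme over $U'$ of positive relative
dimension. We assume that $\pi$ acquires a section over a finite \'etale cover
$U_1\to U$ of degree $e$, which is true after shrinking $U$.

The closed fibres of $\pi$ satisfy the Hasse principle and weak approximation. Say
that a point of $U$ with values in a number field $F$ is \emph{split at $v$} if its
fibre has a point over $F\otimes_kk_v$. Fix a model of $U$. For almost all $v$,
all $v$-integral points are split at $v$. Moreover, by Tsen's theorem, for every
smooth curve mapping to $U$ there are infinitely many places at which all of its
closed points are split.

Let $\sK$ be the cone of $\sC_*(P)\to\sC_*(U)$. A \emph{lifting} of a zero-cycle
$z$ on $U$ is a pair $(\gamma,y)\in\sC_1(U)\oplus Z_0(P)$ with
$z=\partial\gamma+\pi_*y$. Liftings modulo $n$ are defined likewise. Two liftings
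of $z$ are \emph{$n$-equivalent} if their difference vanishes in $H_1(\sK/n)$.
Since $eZ_0(U)\subset\pi_*Z_0(P)$, a lifting modulo $en$ is congruent modulo $n$
to a true lifting.

\begin{prop}\label{p:lift}
Suppose that $z\in Z_0(U)$ has a lifting $\lambda_v$ over $k_v$ for every $v$. For
every finite $S$ and every $n$, it has a lifting over $k$ that is $n$-equivalent
to $\lambda_v$ for all $v\in S$.
\end{prop}

\subsection{The case of a curve}\label{ss:curve}
When $d=1$, we follow Salberger's method, as developed in \cite{CT00,Wi}. Write
$U=C\setminus C_\infty$ and $\lambda_v=(\gamma_v,y_v)$. By (SV2), a chain on $U$ is
determined up to homology by its boundary. Fix a closed point $y_0\in P$ and put
$z_0=\pi_*y_0$. Enlarge $S$ so that $(C,C_\infty)$ has a smooth model
$(\mathcal C,\mathcal C_\infty)$ over $\mathcal O_S$, the points of $z$ and $z_0$
are integral on $\mathcal C\setminus\mathcal C_\infty$, and integral points are
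split outside $S$. Choose $v_0\notin S$ at which all closed points of $U$ are
split.

Let $v\in S$. We claim that for $r\gg0$, the cycle $y_v+ry_0$ is equal in
$h_0(P_v)$ to an effective cycle $y'_v$ with $\pi_*y'_v$ reduced. In a smooth
compactification of $P_v$ mapping to $C_v$, choose a smooth ample complete
intersection curve $\Gamma$ through $y_0$ and the support of $y_v$. It is finite
over $C_v$. For $r\gg0$, the functions in $H^0(\Gamma,\mathcal O(y_v+ry_0))$ that
are constant above $C_\infty$ separate points and tangent vectors above $U$. The
length~$2$ subschemes of the fibres of $\Gamma\to C_v$ form a family of dimension
at most~$1$. So we may take $y'_v=y_v+ry_0+\dv h$, where $h$ is general among the
functions of this space equal to $1$ above $C_\infty$.

Take $r$ so large that $H^0(\mathcal C,\mathcal O(z+rz_0))$ surjects onto
$\mathcal O(\mathcal C_\infty)$. Consider the affine space of functions
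$s\in H^0(C,\mathcal O(z+rz_0))$ equal to $1$ on $C_\infty$. For $v\in S$, it has a
$k_v$-point $s_v$ with $\pi_*y'_v=z+rz_0+\dv s_v$. By strong approximation, it has
a $k$-point $s$ close to the $s_v$ and integral outside $S\cup\{v_0\}$. The divisor
$z+rz_0+\dv s$ is reduced. Its points are split everywhere: at $S$ by the implicit
function theorem, at $v_0$ by choice, and elsewhere because they are integral. It
therefore equals $\pi_*y'$ for an effective cycle $y'$ close to the $y'_v$.

Thus $y'-ry_0$, with a suitable chain, is a lifting of $z$. Near $y'_v$, the
effective cycles whose image lies in our linear system form a smooth variety. By
(SV2) and (R), this lifting is $n$-equivalent to $\lambda_v$. \qed

\subsection{Small representatives}
For a finite \'etale scheme $Z=Z^+\sqcup Z^-$ and a morphism $x:Z\to U$, put
$[x]=x_*[Z^+]-x_*[Z^-]$.

\begin{lem}\label{l:small}
Let $U$ be any smooth variety over $k$ and $z\in Z_0(U)$. Let $\gamma_v$ be a chain
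on $U_v$ for each $v$ in a finite set $S$. There are sequences of chains $\gamma_j$
and morphisms $x_j:Z_j\to U$ over $k$, with $[x_j]=z-\partial\gamma_j$, such that
for $v\in S$:
\begin{enumerate}
\item the schemes $Z_j^\pm\otimes k_v$ can be identified with fixed schemes
$Z_v^\pm$, in such a way that $x_j$ tends to a point $x_v\in U(Z_v)$ with
$[x_v]=z-\partial\gamma_v$;
\item for each $n$ and all large $j$, the chain $\gamma_v-\gamma_j$ is homologous
modulo $n$ to the small chain from $[x_v]$ to $[x_j]$.
\end{enumerate}
In the situation of \S\ref{ss:setup}, after adding to $S$ finitely many places at
which we put $\gamma_v=0$, we can also arrange that the $x_j$ are split outside $S$.
\end{lem}

\begin{proof}
Normalize the components of the $\gamma_v$ and descend them to number fields. We
obtain a smooth affine curve $\Gamma^\circ=\Gamma\setminus\Gamma_\infty$ over $k$,
possibly disconnected, and a morphism $\varphi:\Gamma^\circ\to U$, such that each
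$\gamma_v$ is the image of a chain on $\Gamma^\circ_v$. The boundary of this chain
is $\dv f_v$, with $f_v=1$ on $\Gamma_\infty$. Choose an effective divisor $E$ on
$\Gamma^\circ$ such that each $E+\dv f_v$ is effective and has more than
$\deg\Omega^1(\Gamma_\infty)$ distinct points on every geometric component.

Choose functions $f_j\in H^0(\Gamma,\mathcal O(E))$, equal to $1$ on
$\Gamma_\infty$, that tend to $f_v$ for $v\in S$. Let $\gamma_j$ be the image of a
chain with boundary $\dv f_j$. Then
\[
z-\partial\gamma_j=(z+\varphi_*E)-\varphi_*(E+\dv f_j).
\]
Represent the first term by a fixed morphism. Represent the second by
$x'_j:Z'_j\to\Gamma^\circ$, where $Z'_j$ is the disjoint union of the points of
$E+\dv f_j$, repeated according to multiplicity. There are finitely many \'etale
$k_v$-algebras of each degree. Passing to a subsequence, we may assume that
$Z'_j\otimes k_v\simeq Z'_v$ and that $x'_j$ has a limit $x'_v$, which represents
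$E+\dv f_v$. This proves (1).

Let $T$ be the fibre through $x'_v$ of the morphism from
$R_{Z'_v/k_v}\Gamma^\circ$ to the Picard scheme of
$(\Gamma_v,\Gamma_{\infty,v})$. It contains the $x'_j$. It is smooth at $x'_v$,
because no non-zero section of $\Omega^1(\Gamma_\infty)$ vanishes on the image of
$x'_v$. By (SV2), the divisor $[x']-[x'_v]$ bounds a family of chains on
$\Gamma^\circ$ over $T^h$. Since $h_1(\Gamma_v^\circ)=0$, this family represents the
small chain, and (2) follows.

For the last assertion, enlarge $S$ so that $z$, $\Gamma$, $\Gamma_\infty$, $E$ and
$\varphi$ spread out over $\mathcal O_S$, with $E$ disjoint from $\Gamma_\infty$,
and so that integral points are split outside $S$. Choose $v_0\notin S$ at which
all closed points of $\Gamma^\circ$ are split. By strong approximation, we can take
the $f_j$ integral outside $S\cup\{v_0\}$. Their zeros are then integral there.
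\end{proof}

\subsection{Proof of Proposition~\ref{p:lift}}
Write $\lambda_v=(\gamma_v,y_v)$ and $n'=en$. Enlarge $S$ so that the points of $z$
are split outside $S$, and apply Lemma~\ref{l:small}. At the places that the lemma
adds, we use liftings of the form $(0,y_v)$. For $v\in S$ and $x\in U(Z_v)$ near
$x_v$, let $\varepsilon(x)$ be the small chain modulo $n'$ from $[x_v]=\pi_*y_v$ to
$[x]$. Then $\lambda(x)=(\varepsilon(x),y_v)$ is a lifting of $[x]$ modulo $n'$. It
suffices to find, for some large $j$, a lifting of $[x_j]$ that is $n$-equivalent
to $\lambda(x_j)$ at each $v\in S$. We shall move these data onto a single
geometrically connected curve.

Let $B\subset\P^N$ be a smooth compactification of $U$, and let $\rho$ be a large
integer. Let $\Lambda$ range over the $d$-tuples of linear forms on $\P^N$ whose
coefficients are polynomials of degree $\leq\rho$ in a variable $t$. Let
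$C_\Lambda\subset B\times\P^1$ be the zero locus of $\Lambda$, and put
$C^\circ_\Lambda=C_\Lambda\cap(U\times\A^1)$. Being an intersection of $d$ ample
divisors, $C_\Lambda$ is geometrically connected.

Fix $v\in S$. Consider the triples $(x,\tau,\Lambda)$ such that $C_\Lambda$ is a
smooth curve and $(x,\tau)$ is a morphism $Z_v\to C_\Lambda^\circ$, with $x$ near
$x_v$. Call a triple \emph{good} if $\lambda(x)$ is $n'$-equivalent to the image of
a lifting modulo $n'$ of the divisor $[(x,\tau)]$, relative to the fibration
$P\times_UC^\circ_\Lambda\to C^\circ_\Lambda$.

\emph{Goodness is open in every family of triples with smooth base.} Let
$(\delta,y)$ be a suitable lifting at a point $o$ of the base. By smoothness, $y$
extends over the henselization at $o$. By (SV2), $\delta$ then extends modulo $n'$,
up to homology. We obtain two families of liftings of $[x]$ that are
$n'$-equivalent at $o$. By (R), they are $n'$-equivalent near $o$.

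\emph{There is a good triple.} Let $\Sigma\subset U_v$ be the reduced finite
subscheme formed by $x_v(Z_v)$ and the image of the support of $y_v$. Choose an
embedding $\iota:\Sigma\to\A^1$. Put $\ell=\deg Z_v$, and assume
$\rho\geq\ell\deg\Sigma$. Take $\Lambda_0$ general among the $\Lambda$ such that
$\Lambda(t)(b)$ vanishes to order $\ell$ at $t=\iota(b)$ for all
$b\in\Sigma(\bar k)$. The base locus is supported on the graph of $\iota$, and there
the differentials along $B$ are arbitrary. So $C_{\Lambda_0}$ is a smooth curve, by
Bertini's theorem. It contains the graph of $\iota$. Hence
$(x_v,\iota\circ x_v,\Lambda_0)$ is good, with the lifting $(0,y_v)$.

\emph{There is a good triple in which $\tau$ is an embedding.} Choose an embedding
$\nu:Z_v\to\A^1$ and put $\tau_s=\iota\circ x_v+s\nu$. This is an embedding for
small $s\neq0$. We have $\Lambda_0(\tau_s)(x_v)=O(s^\ell)$, whereas the denominators
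of Lagrange interpolation at $\tau_s(Z_v)$ vanish to order at most $\ell-1$ at
$s=0$. Subtract from $\Lambda_0$ the interpolating polynomials, multiplied by a
linear form that does not vanish on $\Sigma$. This gives a family $\Lambda_s$,
rational in $s$ and equal to $\Lambda_0$ at $s=0$, with
$\Lambda_s(\tau_s)(x_v)=0$. By openness, $(x_v,\tau_s,\Lambda_s)$ is good for
small $s$.

The triples in which $\tau$ is an embedding form an open subset of a vector bundle
over the space of pairs $(x,\tau)$. This variety is smooth over the space of points
$x$, and its fibres are rational. So for large $j$, the good triples above $x_j$
contain a non-empty $v$-adic open set, for every $v\in S$. Weak approximation gives
a triple $(x_j,\tau,\Lambda)$ over $k$ that is good at all $v\in S$. The divisor
$[(x_j,\tau)]$ on $C^\circ_\Lambda$ has the desired liftings modulo $en$ at $S$, and
its points are split outside $S$. We conclude by \S\ref{ss:curve}. \qed

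\section{From Suslin homology to \'etale cohomology}\label{s:et}

We view an effective geometric motive $\sM$ over $k$ as a motivic complex
\cite{MVW}. For $k\subset F\subset\bar k$, put
\[
\sC_F=\sM(F)\otimes^{L}\Z/n,\qquad \sE_F=R\Gamma(F,\sC_{\bar k}),\qquad
\sD_F=\mathrm{cone}(\sC_F\to\sE_F).
\]
We write $\sC_v,\sE_v,\sD_v$ when $F=k_v$. For $S\subset\Omega$, let $\sC_S$ be the
homotopy fibre of $\sC_k\to\prod_{v\in S}\sC_v$, and define $\sE_S$ and $\sD_S$
likewise. The arguments are displayed as in $\sD_S(\sM,n)$, and a smooth variety
$Y$ stands for its motive $\sM(Y)$. Put
\[
\Delta(Y,n)=\mathrm{Ker}\Big(H_1\sD_k(Y,n)\to\prod_vH_1\sD_v(Y,n)\Big).
\]
This is the image of $H_1\sD_\Omega(Y,n)$. It has a boundary map to $h_0(Y)/n$.

Let $Y$ be smooth and projective of dimension $d$, and let $\sM=\sM(Y)(j)[2j]$ with
$j\geq0$. By duality, $H_i\sC_F$ is the motivic cohomology group
$H^{2d+2j-i}(Y_F,\Z/n(d+j))$. Over $\bar k$ it agrees with \'etale cohomology.
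Hence $\sC_F\to\sE_F$ is the usual map from motivic to \'etale cohomology.

\subsection{Passing to an open subset}

\begin{lem}\label{l:open}
If $U$ is a dense open subset of a smooth variety $B$, then
$H_1\sD_\Omega(U,n)\to H_1\sD_\Omega(B,n)$ is onto.
\end{lem}

\begin{proof}
By Gysin triangles and resolution of singularities, the cone of $\sM(U)\to\sM(B)$ is
a successive extension of motives $\sM(Y)(j)[2j-r]$, with $Y$ smooth and projective,
$j\geq1$ and $r\geq0$. It suffices to show that $H_i\sD_\Omega(\sM(Y)(j)[2j],n)=0$
for $i\geq0$.

By the Beilinson--Lichtenbaum theorem \cite{Vo} and the Gersten resolution, $\sD_F$
is filtered by the complexes indexed by $q\geq j+1$ whose term of homological degree
$a+2j-q$ is
\[
\bigoplus_{y\in Y_F,\ \dim\overline{\{y\}}=a}H^{a+q}\big(F(y),\mu_n^{\otimes(a+j)}\big).
\]
For $q\geq3$, the complex over $k$ is isomorphic to the product of the complexes
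over the $k_v$, in which only real places contribute. This follows from (PT1),
because the fields $\bar k(y)$ have cohomological dimension $a$.

The case $q=2$, $j=1$ remains. It gives Kato's complex, with homology $KH_a$.
Jannsen \cite{Ja} proved that $KH_a(Y)\to\bigoplus_vKH_a(Y_v)$ is bijective for
$a>0$ and injective for $a=0$. Kerz and Saito \cite{KeS} proved that $KH_a(Y_v)=0$
for $a>0$ when $v\nmid n$ is a place of good reduction. So the sum may be replaced
with a product, and the homotopy fibre has no homology in degrees $\geq0$.
\end{proof}

\subsection{Places of good reduction}

\begin{lem}\label{l:good}
Let $Y$ be rationally connected. Every $n$ has a multiple $n'$ such that
$H_1\sD_v(Y,n')\to H_1\sD_v(Y,n)$ vanishes for almost all $v$.
\end{lem}

\begin{proof}
We may assume that $n$ is a power of a prime $l$. Put $d=\dim Y$. Tian and Xu prove
that $H^{2d-2}(-,\Z_l(d-1))$ is generated by classes of curves, for a smooth
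projective separably rationally connected $d$-fold over a finite or algebraically
closed field of characteristic $\neq l$. (See \cite[Theorems~1.3 and~1.6]{TX}, and
apply the former to the product with $\P^1$.)

Discarding finitely many places, we assume that $v\nmid l$ and that $Y_v$ has a
smooth projective model $\mathcal Y$ with separably rationally connected special
fibre $Y_{\mathbf F}$. We may also assume that the degree identifies $\CH_0(Y_v)$
with $\Z$ \cite{KSz}. Then $H_1\sD_v(Y,n')$ is the cokernel of
$\CH^d(Y_v,1;\Z/n')\to H^{2d-1}(Y_v,\mu_{n'}^{\otimes d})$.

By Hochschild--Serre and local duality, the torsion subgroup of
$H^{2d}(Y_v,\Z_l(d))$ is a quotient of that of the coinvariants of
$H^{2d-2}(\bar Y,\Z_l(d-1))$ under the decomposition group. The Galois action on
the latter module factors through a finite group, so the exponent of this torsion
is bounded independently of $v$. Let $n'/n$ be a power of $l$ that kills it. We must
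show that every $\xi\in H^{2d-1}(Y_v,\Z_l(d))$ comes, modulo $n$, from
$\CH^d(Y_v,1;\Z/n)$.

By Tian--Xu, the residue of $\xi$ is the class modulo $n$ of a one-cycle $c$ on
$Y_{\mathbf F}$. Being a residue, it dies in
$H^{2d}(\mathcal Y,\mu_n^{\otimes d})$. This group is $\CH_1(\mathcal Y)/n$, by
Saito--Sato \cite{SS}. By localization, $c$ is therefore the residue of an element
of $\CH^d(Y_v,1;\Z/n)$. After subtracting it, we are left with a class in
\[
H^{2d-1}(\mathcal Y,\mu_n^{\otimes d})
=H^1\big(\mathbf F,H^{2d-2}(\bar Y,\mu_n^{\otimes d})\big).
\]
Corestriction from any finite extension of $\mathbf F$ maps onto this group. For
almost all $v$, there is an unramified extension of $k_v$ over which $\mu_n$ and a
generating set of curves are defined. Over it, the group is generated by the cup
products of a curve and a unit. These come from higher Chow groups, and so do their
corestrictions.
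\end{proof}

\subsection{Climbing a Severi--Brauer fibration}

\begin{prop}\label{p:step}
Let $Y\to B$ be a morphism of rationally connected varieties that compactifies a
fibration $P\to U$ as in \S\ref{ss:setup}. Every $n$ has a multiple $n''$ such that
the image of $\Delta(B,n'')$ in $\Delta(B,n)$ is contained in the image of
$\Delta(Y,n)$.
\end{prop}

\begin{proof}
We claim that for every $n$ and every finite $S$, the map
\begin{equation}\label{eq:zero}
H_1\sD_\Omega(\sK,en)\longrightarrow H_1\sD_S(\sK,n)
\end{equation}
is zero. Grant this. Choose $n'$ as in Lemma~\ref{l:good} for $Y$, let $S$ contain
the exceptional places, and put $n''=en'$. An element of $\Delta(B,n'')$ lifts to
$H_1\sD_\Omega(U,n'')$ by Lemma~\ref{l:open}. By the claim, its image in
$H_1\sD_S(U,n')$ lifts to $H_1\sD_S(P,n')$. This gives an element of
$H_1\sD_k(Y,n')$ that vanishes at $S$. Its image at level $n$ vanishes at all
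places, as required.

We prove the claim. By (SV1) and the Leray spectral sequence of $\pi$, the complex
$\sC_{\bar k}(\sK,n)$ has no homology in degrees $\leq2$. Its homology in degree $3$
is $R_{L/k}\mu_n$, where $L$ is the algebra of constants of $U'$. This has two
consequences.

(a) \emph{The map $H_1\sE_\Omega(\sK,n)\to H_1\sE_S(\sK,n)$ is zero.} By (PT1), the
target is $H^2_S(k,R_{L/k}\mu_n)$. It embeds in $\Br(L)$, by weak approximation for
$L^*$. The image consists of everywhere locally trivial Brauer classes, so it is
zero.

(b) \emph{For finite $v$, the integral homology group $H_1(\sK(k_v))$ maps to zero
in $H_1\sE_v(\sK,n)$.} The fibration $P_1\to U_1$ obtained by base change has a
section, and its closed fibres have $A_0=0$. So over $k_v$ it is bijective on $h_0$
and onto on $h_1$. By transfer, $e$ kills $H_1(\sK(k_v))$. Now
$H_1\sE_v(\sK,n)=\Br(L\otimes k_v)[n]$, and the transition map from level $en$ to
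level $n$ is multiplication by $e$. This proves (b).

Let $\kappa\in H_1\sD_\Omega(\sK,n)$ come from level $en$. Its boundary in
$H_0\sC_\Omega(\sK,n)$ is represented by a cycle $z\in Z_0(U)$ together with local
liftings modulo $en$. We may replace these with true liftings $\lambda_v$. Let
$\lambda$ be the global lifting given by Proposition~\ref{p:lift}. The boundary of
$\kappa$ is then the image of the family
$(\lambda_v-\lambda)_v\in\prod_vH_1\sC_v(\sK,n)$, which vanishes at $S$. By (b), this
family lifts to an element of $\prod_{v\notin S}H_2\sD_v(\sK,n)$. Modifying $\kappa$
by that element does not change its image in $H_1\sD_S(\sK,n)$, and makes it come
from $H_1\sE_\Omega(\sK,n)$. By (a), the map \eqref{eq:zero} is zero.
\end{proof}

\section{Homogeneous spaces over fields of cohomological dimension one}
\label{s:cd1}

In this section, $F$ is a countable field with $\mathrm{cd}(F)\leq1$. Over fields of
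cohomological dimension $\leq1$, homogeneous spaces of connected linear groups have
rational points, by Steinberg and Springer \cite[III.2.3--2.4]{Se}. For a smooth
variety, $A_0$ refers here to a smooth compactification.

\begin{prop}\label{p:cd1}
If $V$ is a homogeneous space of a connected linear group over $F$, then $A_0(V)=0$.
\end{prop}

The next lemma refines a case of the norm theorem of Izquierdo and Lucchini Arteche
\cite{ILA} by keeping track of units.

\begin{lem}\label{l:norm}
Let $K$ be the function field of a curve over $F$, and let $f\in K^*$ be a unit at a
finite set $\Sigma$ of places. Let $V$ be a homogeneous space of a connected linear
group over $K$, and let $p$ be a prime. There are a finite extension $K'/K$ with
$V(K')\neq\varnothing$ and an element $g\in K'^*$, which is a unit above $\Sigma$,
such that $N_{K'/K}(g)=f^m$ with $m$ prime to $p$.
\end{lem}

\begin{proof}
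We describe two ways of replacing $(K,f)$ with a pair $(K',g)$ that satisfies the
conditions on $g$. The first is to take any extension of degree prime to $p$, with
$g=f$.

For the second, let $D$ be a central division algebra of degree $p$ over $K$. As
$\mathrm{cd}(K)\leq2$, we have $f=\mathrm{Nrd}(g)$ for some $g\in D^*$ \cite{MS}. Let
$b\in\Sigma$. If $D_b$ is a division algebra, then $g$ is integral at $b$. If $D_b$ is
split, then $g$ differs from an integral matrix by an element of $\SL_p(K_b)$, which
is a product of commutators. By weak approximation, we may multiply $g$ by
commutators of $D^*$ so that its characteristic polynomial becomes integral at
$\Sigma$. Let $K'\subset D$ be a maximal subfield containing $g$. Then $g$ has norm
$f$, hence is a unit above $\Sigma$.

Since $K$ is countable, we can iterate these operations so that the union $K_\infty$
has no non-trivial finite extension of degree prime to $p$ and no central division
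algebra of degree $p$. Its absolute Galois group is pro-$p$, and
$H^2(K_\infty,\Z/p)=0$ by \cite{MS}. So $\mathrm{cd}(K_\infty)\leq1$, and $V$ has a
point at some finite stage.
\end{proof}

\begin{lem}\label{l:fib}
Let $\pi:Y\to B$ be a morphism of smooth projective integral varieties over $F$.
Suppose that over a dense open subset $U$, its fibres are smooth compactifications of
homogeneous spaces of connected linear groups, and its closed fibres have $A_0=0$.
Then $\pi_*$ is injective on $\CH_0(Y)$.
\end{lem}

\begin{proof}
Let $z$ be a zero-cycle supported over $U$ whose image vanishes in $\CH_0(B)$. Write
$\pi_*z=\varphi_*\dv f$ as in (M). Apply Lemma~\ref{l:norm} on each component of the
curve, with $\Sigma=\varphi^{-1}(B\setminus U)$. We find that a multiple $mz$, with
$m$ prime to $p$, is rationally equivalent to a cycle $z'$ supported over $U$ with
$\pi_*z'=0$ in $Z_0(U)$. Such a cycle is a sum of cycles of degree $0$ in closed
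fibres, so $mz=0$ in $\CH_0(Y)$. As $p$ is arbitrary, $z=0$ in $\CH_0(Y)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:cd1}]
A connected linear group $G$ over $F$ has a Borel subgroup, so it is birational to
the product of a torus and an affine space. Tori over finite extensions of $F$ have
trivial $R$-equivalence \cite{CTS77}. The proposition therefore holds for torsors.

In general, write $V=G/J$ and embed $J$ in $\SL_n$. The variety $(G\times\SL_n)/J$ is
an $\SL_n$-torsor over $V$ and a $G$-torsor over $\SL_n/J$. By Lemma~\ref{l:fib}, it
suffices to prove that $A_0(\SL_n/J)=0$. This group depends only on $J$, and we denote
it by $A(J)$.

Let $J'\subset J$ be normal, and embed $J''=J/J'$ in $\SL_r$. The fibres of
$(\SL_n\times\SL_r)/J\to\SL_r/J''$ are homogeneous spaces of $\SL_n$ with geometric
stabilizer $J'$. By Lemma~\ref{l:fib}, $A(J)$ vanishes if $A(J'')$ does and if $A$
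vanishes on all forms of $J'$ over finite extensions of $F$. If $J$ is connected, then
$\SL_n(F')$ acts transitively on $(\SL_n/J)(F')$ for every finite $F'/F$, so $A(J)=0$.
We may thus assume that $J$ is finite.

To treat the $p$-primary part of $A(J)$, we may assume that the absolute Galois group
of $F$ is pro-$p$. It then stabilizes a $p$-Sylow subgroup $J_p$. Every closed point
of $\SL_n/J$ lifts to $\SL_n/J_p$ with the same residue field, so $A(J_p)$ surjects
onto $A(J)$. Finally, $J_p$ is a successive central extension of copies of $\mu_p$,
which has no non-trivial forms here, and $\SL_n/\mu_p$ is stably rational.
\end{proof}

\section{Passing to symmetric powers}\label{s:sym}

The use of symmetric powers to make up for a missing rational point goes back at
least to Krashen \cite{Kr}. Let $X$ be rationally connected over $k$, and let
$m\geq2$. Let $E\subset(\A^3)^m$ be the set of tuples of distinct points. The variety
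$R=E/\fS_m$ is rational. Put $W^\circ=(X^m\times E)/\fS_m$. The fibre of
$W^\circ\to R$ above a finite \'etale subscheme $Z\subset\A^3$ is the Weil
restriction of $X_Z$.

Let $W$ be a smooth projective compactification of $W^\circ$ that maps to
$\mathrm{Sym}^mX$. It is rationally connected and carries a tautological finite
correspondence $\sigma:W\to X$. Blowing up the locus where two points of $\A^3$
collide gives a geometrically irreducible divisor whose inertia group is generated by
a transposition. We choose $W$ so that this divisor appears in its boundary.

\begin{lem}\label{l:symH}
The map $\sigma^*:\Sha^1_\omega(k,H(X))\to\Sha^1_\omega(k,H(W))$ is bijective.
\end{lem}

\begin{proof}
Cohomology is taken with coefficients $\Q/\Z(1)$. The variety $\bar X^m\times\bar E$
is simply connected, and its $H^2$ is $H(X)^m$. Pullback to it gives a retraction of
$\sigma^*$, so that $H(W)=H(X)\oplus H'$. By Hochschild--Serre, the restriction of an
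element of $H'$ to $\bar W^\circ$ comes from a class in
$H^2(\fS_m,\Q/\Z(1))=\Br(\bar R)$. A point of $X(\bar k)$ defines a section of
$\bar W^\circ\to\bar R$, which shows that this class is unramified. It is zero, since
$R$ is rational.

Thus $H'$ is the kernel of restriction to $\bar W^\circ$. Let $D$ be the permutation
module on the geometric boundary divisors. Then $H'$ is the quotient of
$D\otimes\Q/\Z$ by the residue $\delta/2$ of the sign character, where $\delta$ is the
sum of the divisors along which it ramifies. So $H'=D'\otimes\Q/\Z$ with
$D'=D+\Z\,\delta/2$. One term of $\delta$ is Galois invariant, and replacing it with
$\delta/2$ gives a permutation basis of $D'$. By Shapiro's lemma and Chebotarev's
theorem, $\Sha^1_\omega(k,H')=0$.
\end{proof}

\begin{lem}\label{l:symZ}
Let $\zeta=(z,(\gamma_v))\in\cZ(X)$. For some $m$ with $W(k)\neq\varnothing$, there is
an element $\zeta'=(w,(\gamma'_v))\in\cZ(W)$ such that $\sigma_*w=z$ in $\CH_0(X)$ and
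$\theta(\sigma_*\zeta')=\theta(\zeta)$.
\end{lem}

\begin{proof}
Let $n_0$ and $S_0$ be as in \S\ref{ss:theta}. By Koll\'ar--Szab\'o \cite{KSz}, there
is a finite set $S\supset S_0$ such that for $v\notin S$ and every finite $F/k_v$, the
set $X(F)$ is a single $R$-equivalence class. For such $v$ and any $m$, all points of
$W^\circ(k_v)$ are rationally equivalent on $W_v$. Indeed, each is equivalent in its
fibre over $R$ to a point of a fixed constant section, and $R$ is rational.

Apply Lemma~\ref{l:small} to $z$ and $(\gamma_v)_{v\in S}$. The schemes $Z_j^\pm$ have
the same degree $m$, which we may assume to be at least $2$. Choose embeddings
$Z_j^\pm\to\A^3$ that converge to embeddings at each $v\in S$. We obtain points
$w_j^\pm\in W^\circ(k)$ tending to points $w_v^\pm\in W^\circ(k_v)$.

The two limits lie above the same point of $\mathrm{Sym}^mX$. The configurations above
that point form a smooth rational variety, which is open in a product of Weil
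restrictions of configuration spaces of $\A^3$. Hence $w_v^+-w_v^-$ bounds a chain
lying above that point. Its image under $\sigma$ is constant, and therefore homologous
to zero. Add to this chain the small chains from $w_v^\pm$ to $w_j^\pm$, with the
appropriate signs, taken modulo $n_0N_W$. By Remark~\ref{r:exact}, for large $j$ we
obtain a chain $\gamma'_v$ with boundary $w=w_j^+-w_j^-$. By Lemma~\ref{l:small}(2),
$\sigma_*\gamma'_v$ is homologous to $\gamma_v-\gamma_j$ modulo $n_0$. For $v\notin S$,
take any chain with boundary $w$. Since $\sigma_*w=z-\partial\gamma_j$, the lemma
follows.
\end{proof}

\section{Zero-cycles that are everywhere locally trivial}\label{s:end}

We may assume that $\dim X\geq1$.

\subsection{Proof of Theorem~\ref{t:main}(i)}
By Lemmas~\ref{l:symH} and~\ref{l:symZ}, we are reduced to the following situation. We
have a point $w_0\in W(k)$ and an element $(w,(\gamma_v))\in\cZ(W)$ killed by $\theta$,
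and we must prove that $\sigma_*w=0$ in $\CH_0(X)$.

We first show that for every $n$, the class of $w$ in $\CH_0(W)/n$ is the boundary of an
element of $\Delta(W,n)$. Choose $n'$ as in Lemma~\ref{l:good}, and a finite set $S$
containing the exceptional places. Let $\widetilde\sC$ be the degree $0$ part of the
Suslin complex of $\bar W$, modulo $n'$. It has no homology in degrees $\leq1$. The class
$u$ of \S\ref{ss:theta} defines a morphism $\widetilde\sC\to M_{n'}[2]$, which is
bijective on $H_2$ by (SV1). By (PT1), it identifies $H^0_S(k,\widetilde\sC)$ with
$H^2_S(k,M_{n'})$. By (PT2), the class of $(w,(\gamma_v)_{v\in S})$ in
$H_0\sC_S(W,n')$ therefore dies in $H_0\sE_S(W,n')$. So it lifts to $H_1\sD_S(W,n')$,
and the image of this lift at level $n$ lies in $\Delta(W,n)$.

Next we split Brauer classes generically, as in \cite{CTM}. Construct fields
$k(W)=K_0\subset K_1\subset\cdots$, where $K_{i+1}$ is the function field of the Weil
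restriction to $K_i$ of a Severi--Brauer variety over a finite extension of $K_i$. These
fields are countable. We can therefore arrange that every finite extension of
$F=\bigcup K_i$ has trivial Brauer group, so that $\mathrm{cd}(F)\leq1$. Let $\eta$ be the
generic point of $W$. By hypothesis, $\sigma(\eta)-\sigma(w_0)$ vanishes in $A_0(X_F)$,
hence in $A_0(X_{K_r})$ for some $r$.

Choose smooth projective models $Y_r\to\cdots\to Y_0=W$ of the fields $K_i$. They are
rationally connected. The homomorphism
\[
\delta:\CH_0(W)\to A_0(X),\qquad y\mapsto\sigma_*y-\deg(y)\,\sigma_*w_0,
\]
kills the images of the closed points of a dense open subset of $Y_r$, by spreading out.
Hence it kills the image of $\CH_0(Y_r)$. On the other hand, $r$ applications of
Proposition~\ref{p:step} show that $w$ lies in this image modulo $N_X$. Therefore
$\sigma_*w=\delta(w)\in N_XA_0(X)=0$. \qed

\subsection{Gerbes over homogeneous spaces}
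Let $\cG\to Y$ be a gerbe over a smooth variety, banded by a finite Galois module $M$. A
\emph{model} of $\cG$ is a variety that is a torsor over $\cG$ under a product of special
linear groups. Models exist. Indeed, over a field splitting $M$, Gabber's theorem
\cite{dJ} provides for each character of $M$ a vector bundle on $\cG$ of that weight.
Pushing forward their sum gives a faithful vector bundle. We add the inverse of its
determinant and take frames of determinant~$1$. Any two models are stably birational, as
their fibre product over $\cG$ shows.

\begin{lem}\label{l:gerbe}
If $V$ is a homogeneous space of a connected linear group $G$, then every model of such a
gerbe $\cG\to V$ is stably birational to a homogeneous space of a connected linear group.
\end{lem}

\begin{proof}
After an isogeny, a Levi subgroup of $G$ is the product of a simply connected group and a
torus. Multiplication by $|M|$ on the torus gives a tower of isogenies
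$\cdots\to G_2\to G_1\to G$ in which $\varinjlim H^q(\bar G_i,M)=0$ for $q=1,2$. The Leray
spectral sequences of the morphisms $V\to[V/G_i]$ show that
$H^2(V,M)=\varinjlim H^2([V/G_i],M)$. So for some $i$, the gerbe $\cG$ is the pullback of a
gerbe $\mathcal H\to[V/G_i]$.

The stack $\mathcal H$ is a gerbe over the ground field, with affine stabilizers. It has a
faithful vector bundle, obtained by pushing one forward from a finite extension. Hence it
has an $\SL_N$-torsor $V'$ that is a variety. Then $\cG\times_{\mathcal H}V'$ is a model of
$\cG$ and is homogeneous under $G_i\times\SL_N$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:main}(ii)}
Choose a symmetric power for which $W$ has a rational point $w_0$. By
Lemma~\ref{l:symH}, it suffices to show that every $\chi\in\Sha^1_\omega(k,H(W))^D$ lies in
$\theta(\cZ(W))$.

Embed $\bar k$ in $\mathbf C$ and put $\Pi=H_2(W(\mathbf C),\Z)=\pi_2(W(\mathbf C))$. Choose
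$n$ that kills the torsion of $\Pi$ and such that $\Sha^1_\omega(k,M_n^\vee)$ surjects onto
$\Sha^1_\omega(k,H(W))$. Let $g$ be the order of the image of the Galois group in
$\mathrm{Aut}(\Pic\,\bar W)$, and put $n'=gn$. We use compatible resolutions of $M_{n'}$ and
$M_n$ by sheaves killed by $n'$. Let $u'$ be the cochain of \S\ref{ss:theta} at level $n'$.
We normalize it by $u'(w_0)=0$, which makes it a cocycle. By (PT2), the pullback of $\chi$
to level $n'$ is represented by a class $(m',(t'_v))\in H^2_\Omega(k,M_{n'})$. Let $u$, $m$,
$t_v$ be the images of $u'$, $m'$, $t'_v$ at level $n$.

Let $\cG'\to\cG$ be the gerbes over $W$ of trivializations of $u'-m'$ and of $u-m$. Choose
models $Y'\to Y$ above this morphism, and let $\pi:Y\to W$ be the projection. There is a
tautological cochain $h\in I^1(Y)$ with
\begin{equation}\label{eq:h}
dh=\pi^*u-m .
\end{equation}
The cochain $-t'_v$ is an object of $\cG'$ above $w_0$ over $k_v$. It lifts to a point of
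$Y'(k_v)$, whose image $y_v\in Y(k_v)$ satisfies $h(y_v)=-t_v$ up to a coboundary.

\emph{The family $(y_v)$ is orthogonal to the unramified Brauer group of $Y$.} The map
$Y(\mathbf C)\to W(\mathbf C)$ is a fibre bundle. Its fibre has $\pi_1=\Pi/n$ and $\pi_2=0$,
and the boundary map $\Pi\to\Pi/n$ is the reduction, by the choice of $u$. So $Y(\mathbf C)$
is simply connected, and its second homology group is the torsion-free group $n\Pi$. As
$\Pic(\bar W)=\mathrm{Hom}(\Pi,\Z)$, the Kummer sequence gives
\[
\bar k[Y]^*=\bar k^*,\qquad \Pic(\bar Y)=\mathrm{Hom}(n\Pi,\Z),\qquad \Br(\bar Y)=0 .
\]
The same holds for $Y'$, with $n'$ in place of $n$. Thus $\Pic(\bar Y)\to\Pic(\bar Y')$ is $g$
times an isomorphism of Galois lattices, and it induces zero on $H^1(k,-)$. Every element of
$\Br(Y)$ therefore becomes constant on $Y'$. Since the $y_v$ come from $Y'$, the assertion
follows from global reciprocity.

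\emph{A smooth compactification $Y^c$ of $Y$ satisfies $(E)$.} An open subset of $Y$ is fibred
over the rational variety $R$. By Lemma~\ref{l:gerbe}, the fibres are stably birational to
homogeneous spaces. So they are rationally connected after compactification, and the closed
ones satisfy $(E)$ by \cite[Th\'eor\`eme~A]{HW20}. For a fibration over projective space with
these two properties, the total space satisfies $(E)$ \cite[Corollary~8.4]{HW16}. Since $Y^c$
is rationally connected, this means that \eqref{eq:E} is exact for $Y^c$
\cite[Rappel~1.3]{HW20}.

Hence there is a zero-cycle $y$ of degree $1$ on $Y$ that is rationally equivalent to $y_v$ on
$Y^c_v$ for all $v$. Let $S$ be a finite set outside which $A_0(W_v)=0$ and all classes of
$\Sha^1_\omega(k,M_n^\vee)$ vanish. By Lemma~\ref{l:wa}, we may assume that for $v\in S$ there
is a chain $\beta_v$ on $Y_v$ with $\partial\beta_v\equiv y-y_v$ modulo $n'N_W$. Put
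$w=\pi_*y-w_0$. By Remark~\ref{r:exact}, there is an element $(w,(\gamma_v))\in\cZ(W)$ with
$\gamma_v\equiv\pi_*\beta_v$ modulo $n'$ for $v\in S$. By \eqref{eq:h},
\[
u(w)=m+d\,h(y),\qquad \int_{\gamma_v}u=h(y)-h(y_v)=h(y)+t_v\quad(v\in S).
\]
So this element has the same class as $(m,(t_v))$ in $H^2_S(k,M_n)$. Its image under $\theta$
is $\chi$. \qed

\subsection{End of the proofs}
The map $\cZ(X)\to\Sha_0(X)$ is onto. Its kernel is generated by the pairs
$(\partial\gamma,(\gamma)_v)$, which $\theta$ kills, and by the pairs $(0,(\gamma_v))$. On the
latter, $\theta$ is the sum of the local pairings with the groups $h_1(X_v)=\CH^d(X_v,1)$. So
the image of this kernel under $\theta$ is the annihilator of $\Sel(X)$, and $\theta$ induces a
homomorphism
\[
\Sha_0(X)\longrightarrow\Sel(X)^D .
\]
Under the hypothesis of Theorem~\ref{B}, it is injective by Theorem~\ref{t:main}(i). For a
homogeneous space, it is bijective by Proposition~\ref{p:cd1} and Theorem~\ref{t:main}. Together
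with \cite[Th\'eor\`eme~A]{HW20}, this proves Theorems~\ref{A} and~\ref{B}. \qed

\begin{proof}[Proof of the corollary]
We have $\Sha^1(k,H(X))\subset\Sel(X)\subset\Sha^1_\omega(k,H(X))$. The three groups coincide if
all decomposition groups are cyclic, and they vanish if all Sylow subgroups are cyclic. If
$\Br(\bar X)=0$, the first is $\Sha^2(k,\Pic\,\bar X)$, which is dual to $\Sha^1(k,T)$. This proves
(1) and (2).

For (3), birational invariance allows us to take an equivariant compactification. It has a
universal torsor $\mathcal T$ that is the complement of a closed subset of codimension $\geq2$ in
an affine space. Up to sign, $u$ is the Kummer boundary of the class of $\mathcal T$. Given
$y\in\mathcal T(k_v)$ and $s\in T(k_v)$, join $y$ to $sy$ by two affine lines in $\mathcal T$ through
a general point. Their image in $X_v$ is a chain $\gamma$ with $\partial\gamma=0$, and $\int_\gamma u$
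is the Kummer class of $s^{\pm1}$. By local duality for tori, an element of
$H^2(k_v,\Pic\,\bar X)$ orthogonal to all these classes is zero. Hence $\Sel(X)=\Sha^1(k,H(X))$.
\end{proof}

\begin{rmk}
We do not know whether $\Sel(X)=\Sha^1(k,H(X))$ for every homogeneous space. It would suffice to
show that $\CH^d(X_v,1)$ detects all elements of $H^1(k_v,H(X))$ at the finite places with
non-cyclic decomposition group. When $\Br(\bar X)=0$, Theorem~\ref{A} shows that this equality is
equivalent to the formula $\Sha_0(X)\simeq\Sha^1(k,T)$ of Conjecture~\ref{conj}.
\end{rmk}

\end{document}
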